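# The complexity of agnostic proper learning of univariate Gaussian mixtures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Known algorithms for properly learning a mixture of $k$ arbitrary univariate Gaussians take time exponential in $k$. We give an agnostic proper learner with running time $\mathrm{poly}(k)\cdot 2^{O(\log^3(1/\epsilon))}$, the optimal sample size $O(k/\epsilon^2)$, and error $3\,\mathrm{OPT}+\epsilon$. Under the randomized Exponential Time Hypothesis, we show that quasi-polynomial time is necessary for every constant approximation factor. For small $k$, we reduce the exponent in the running time of Li and Schmidt from $O(k^4)$ to $O(k)$.

## 1. Introduction

Let $\mathcal G_k$ be the set of mixtures of at most $k$ Gaussian densities on $\mathbb R$, with no restriction on weights, means or variances. For a density $f$, put
$$\mathrm{OPT}=\inf_{g\in\mathcal G_k}\|f-g\|_1 .$$
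An *agnostic proper learner* receives samples from $f$ and outputs $g\in\mathcal G_k$ with $\|f-g\|_1\le C\cdot\mathrm{OPT}+\epsilon$.

### Previous results

Daskalakis and Kamath [DK14] and Acharya, Jafarpour, Orlitsky and Suresh [AJOS14] gave proper learners for $f\in\mathcal G_k$ with running time about $\epsilon^{-(3k-1)}$. Li and Schmidt [LS17] gave an agnostic one, with $C=42$ in their main theorem. It uses $\tilde O(k/\epsilon^2)$ samples and time
$$(k\log(1/\epsilon))^{O(k^4)}+\tilde O(k/\epsilon^2).$$

Polynomial time was known only with a relaxed output. Piecewise polynomial estimates can be found in nearly linear time [ADLS17, CL26]. When $\mathrm{OPT}\le\epsilon$, Liu, Li and Moitra [LLM22] obtain error $\tilde O(\epsilon)$ in time $\mathrm{poly}(k/\epsilon)$, using $\tilde O(k)$ components. They note that all known proper learners take time exponential in $k$. They conjecture that learning and model selection are computationally hard if the number of components cannot be relaxed. The proper estimators of [WY20, HC26] assume a common variance and bounded means.

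### New results

Let $0<\epsilon,\delta<1/4$. Both algorithms work for every density $f$ and succeed with probability $1-\delta$.

**Theorem 1 (polynomial dependence on $k$).** There is an algorithm that draws $n=O((k+\log(1/\delta))/\epsilon^2)$ samples, runs in time
$$n^{O(1)}\cdot 2^{O(\log^3(1/\epsilon))},$$
and outputs $g\in\mathcal G_k$ with $\|f-g\|_1\le 3\,\mathrm{OPT}+\epsilon$.

The sample size matches the folklore $\Omega(k/\epsilon^2)$ lower bound. For constant $\delta$, the time is always quasi-polynomial, and it is polynomial in $k$ whenever $\epsilon\ge 2^{-(\log k)^{1/3}}$.

For fixed $k$, Theorem 1 is slower than [LS17]. The next theorem improves on [LS17] while keeping nearly linear time in that regime.

**Theorem 2 (few components).** There is an algorithm that draws $n=\tilde O((k+\log(1/\delta))/\epsilon^2)$ samples, runs in time $(k\log(1/\epsilon))^{O(k)}+\tilde O(n)$, and outputs $g\in\mathcal G_k$ with $\|f-g\|_1\le 19\,\mathrm{OPT}+\epsilon$.

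The randomized Exponential Time Hypothesis (ETH; see [IP01]) says that, for some $c_0>0$, 3-SAT on $n$ variables has no bounded-error algorithm running in time $O(2^{c_0n})$.

**Theorem 3 (lower bound).** Assume the randomized ETH, and write $L=\log(k/\epsilon)$. There is $c>0$ such that neither task below can be done with probability $2/3$ in time $O(2^{cL^2/\log L})$.

1. Given samples from $f$ with $\mathrm{OPT}\le\epsilon$, output $g\in\mathcal G_k$ with $\|f-g\|_1\le (k/\epsilon)^{1/100}\epsilon$.
2. Given $f$ explicitly as a histogram of size $\mathrm{poly}(k/\epsilon)$, distinguish $\mathrm{OPT}\le\epsilon$ from $\mathrm{OPT}\ge(k/\epsilon)^{1/100}\epsilon$.

Under this hypothesis, then, no agnostic proper learner runs in time $\mathrm{poly}(k/\epsilon)$, and the conjecture of [LLM22] holds in the robust setting of that paper. Among running times $\mathrm{poly}(k)\,2^{O(\log^a(1/\epsilon))}$, the best exponent $a$ lies between $2$ and $3$. We do not determine it. We also leave open whether polynomial time is possible when $\mathrm{OPT}=0$.

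As in [LS17], the algorithms count arithmetic operations and comparisons on real numbers. Theorem 3 concerns Turing machines that read the binary digits of the samples and output rational parameters.

## 2. Preliminaries

Write $\varphi_{\mu,\sigma}$ for the Gaussian density with mean $\mu$ and width (standard deviation) $\sigma$. A *$k$-sum* is a nonnegative combination of at most $k$ such densities. Its *mass* is its integral, and $g(A)=\int_A g$. We use the following known facts.

* **(F1)** The difference of two $k$-sums changes sign $O(k)$ times. This is [KMV10, Proposition 7], with equal variances handled by perturbation.
* **(F2)** A nonzero $k$-sum has at most $k$ local maxima [CW03].
* **(F3)** Let $\hat f$ be the empirical measure of $O((k+\log(1/\delta))/\epsilon^2)$ samples. With probability $1-\delta$, $|\hat f(A)-f(A)|\le\epsilon$ for every union $A$ of at most $k$ intervals [DL01].
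* **(F4)** With $\tilde O((k+\log(1/\delta))/\epsilon^2)$ samples and time, one can find a piecewise polynomial $p$ with $O(k)$ pieces of degree $O(\log(1/\epsilon))$ such that $\|f-p\|_1\le4\,\mathrm{OPT}+\epsilon$ with probability $1-\delta$ [ADLS17].
* **(F5)** The sign vectors realized by $s$ real polynomials of degree at most $j$ in $v$ variables can be listed in $(sj)^{O(v)}$ operations [Ren92]. In particular, feasibility of a system of such inequalities can be decided in this time.

In Sections 3 and 4 we assume that $1/\epsilon$ is a sufficiently large integer and prove the bounds with $O(\epsilon)$ in place of $\epsilon$. Put $\ell=\ln(1/\epsilon)$ and $R=\lceil\sqrt{2\ell}\rceil$. The *core* of $\varphi_{\mu,\sigma}$ is $[\mu-R\sigma,\mu+R\sigma]$. It carries mass at least $1-\epsilon$. Other notation is local to each section.

## 3. Proof of Theorem 1

We compute a minimum-distance estimate in the sense of Yatracos (see [DL01]) by dynamic programming over a tree of intervals. The random dissection is in the spirit of Arora [Aro98]. Summarizing wide components by polynomials follows the fast multipole method [GR87]. Carathéodory's theorem was used to sparsify Gaussian mixtures in [LLM22].

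### 3.1 The objective

Let $X_1,\dots,X_n$ be the samples, which are almost surely distinct. Condition on (F3), and set $\lambda=\epsilon/k$. For integrable $g\ge0$ define
$$D(g)=\sup_A\big[\hat f(A)-g(A)-\lambda J(A)\big],$$
where $A$ ranges over finite unions of intervals and $J(A)$ is the number of connected components. The functional $D$ is nonincreasing in $g$ and 1-Lipschitz in $L^1$.

Splitting $A$ into groups of $k$ intervals gives $\hat f(A)-f(A)\le\epsilon+\lambda J(A)$. Hence $D(g^*)\le\frac12\|f-g^*\|_1+\epsilon$ for every $g^*\in\mathcal G_k$.

For $g,g^*\in\mathcal G_k$, (F1) gives a union $A$ of $O(k)$ intervals with
$$\tfrac12\|g-g^*\|_1=g^*(A)-g(A)=(\hat f-g)(A)+(\hat f-g^*)(A^c)\le D(g)+D(g^*)+O(\epsilon).$$
So $D(g)\le D(g^*)+O(\epsilon)$ implies $\|f-g\|_1\le3\|f-g^*\|_1+O(\epsilon)$. Raising the mass to one cannot increase $D$. It therefore suffices to find a $k$-sum $g$ of mass at most one with
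$$D(g)\le\inf_{\mathcal G_k}D+O(\epsilon).\tag{1}$$

Define the grid
$$Z=\{X_a+t(X_b-X_a):\ a,b\le n,\ t\in\mathbb Z,\ |t|\le2R/\epsilon\}.$$
A *cell* is an interval $(z,z']$ between consecutive points of $Z$. Each sample is the right endpoint of a cell.

The value $D(g)$ is computed by a left-to-right **scan**. Start with $r=\lambda$. At cell $C$, set
$$y=\min\{\lambda,r+g(C)\}-\hat f(C),$$
pay $\max\{-y,0\}$, and replace $r$ by $\max\{y,0\}$.

To see that the total payment is $D(g)$, let $a$ be the optimum over sets $A\subseteq(-\infty,z]$, and let $b$ be the optimum over those that contain $z$. Passing a cell gives
$$b'=\max\{b-g(C),a-\lambda\}+\hat f(C),\qquad a'=\max\{a,b'\}.$$
This is the scan with $r=a-b$. In particular, $D$ depends only on the vector of cell masses, and it is 1-Lipschitz in the $\ell_1$ norm of that vector.

Fix
$$\alpha=\epsilon^2,\qquad \rho=\epsilon^5,\qquad \eta=\lambda/(n|Z|).$$
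Both $\lambda$ and $1/n$ are integer multiples of $\eta$.

### 3.2 A tree for the optimal mixture

A *block* is a nonempty union of consecutive cells. A *tree* has the union of all cells as its root. Each node $I$ selects a cell $C_I\subseteq I$, and its children are the at most two maximal blocks of $I\setminus C_I$. Every cell is selected exactly once.

Let $z_I$ be the right endpoint of $C_I$. We say that $\varphi_{\mu,\sigma}$ *fits* $(I,C_I)$ if its core lies in $\bar I$, $\sigma\ge\alpha|I|$, and $|\mu-z_I|\le3R\sigma$.

**Lemma 4.** From any $g^*\in\mathcal G_k$ one can delete components, increasing $D$ by $O(\epsilon)$, so that the following holds for some tree. Each child is at most $2/3$ as long as its parent, and each remaining component fits some node.

*Proof.* Consider a component of weight $w$ such that all samples in its core lie in an interval $B$ of length $\epsilon\sigma$. The core minus $B$ consists of at most two intervals without samples. Removing these from a set $A$ preserves $\hat f(A)$ and increases $J(A)$ by at most two. It leaves at most $2\epsilon w$ of the component's mass in $A$. So deleting the component increases $D$ by at most $2\lambda+2\epsilon w$. Delete all such components, at total cost at most $4\epsilon$.

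Each remaining core contains two samples whose distance is between $\epsilon\sigma$ and $2R\sigma$. By the definition of $Z$, there is a block $H\subseteq[\mu-3R\sigma,\mu+3R\sigma]$ whose closure contains the core.

Build a random tree by letting $C_I$ be the cell of a uniform point in the middle third of $I$. Follow the nodes containing $H$ until $C_I\subseteq H$, and assign the component to that node. It fits there unless $|I|>\sigma/\alpha$.

The conditional probability of stopping at $I$ is at most $18R\sigma/|I|$. Lengths decrease geometrically along the path, so the probability of stopping with $|I|>\sigma/\alpha$ is at most $54R\alpha=O(\epsilon)$. For some tree, the components that do not fit therefore have total weight $O(\epsilon)$. Delete them. ∎

### 3.3 Short lists

Call $\varphi_{\mu,\sigma}$ *outer* for an interval $I$ if $\sigma\ge\alpha|I|$ and $[\mu-3R\sigma,\mu+3R\sigma]$ is not contained in the interior of $I$. A Gaussian that fits a node is outer for all proper descendants of that node.

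**Lemma 5.** There is a space $V$ of piecewise polynomials on $[0,1]$, with $O(\ell)$ fixed pieces and degree $O(\ell)$, such that every $G=\varphi_{\mu,\sigma}$ outer for $[0,1]$ is within $\rho/\sigma^2$ of $V$ in the supremum norm on $[0,1]$.

*Proof.* Use the breakpoints $2^{-i}$ and $1-2^{-i}$ for $1\le i\le\lceil\log_2(1/\alpha)\rceil$. Every piece $P$ has $|P|\le\max\{\alpha,\operatorname{dist}(P,\{0,1\})\}$.

If $\operatorname{dist}(P,\mu)>4R\sigma$, then $|G'|\le4Re^{-8R^2}\sigma^{-2}\le\rho\sigma^{-2}$ on $P$, and a constant suffices.

Otherwise $|P|\le7R\sigma$, because $G$ is outer. Fourier inversion gives $\|G^{(j)}\|_\infty\le j^{j/2}\sigma^{-j-1}$. Since also $|P|\le1$, the Taylor polynomial of degree $j-1$ has error at most $\sigma^{-2}(7eR/\sqrt j)^j$ on $P$. This is at most $\rho\sigma^{-2}$ for some $j=O(\ell)$. ∎

**Lemma 6.** For every block $I$ and cell $C\subseteq I$, one can construct lists $\mathcal H_I$ and $\mathcal U_{I,C}$ of nonnegative functions in time $n^{O(1)}2^{O(\ell^3)}$. Both contain $0$, and they have the following properties.

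(a) If $h=\sum_i w_i\varphi_{\mu_i,\sigma_i}$ has mass at most one and all its components are outer for $I$, then some $\tilde h\in\mathcal H_I$ satisfies
$$\|h-\tilde h\|_{L^1(I)}=O\Big(\eta+\rho\sum_iw_i|I|^2/\sigma_i^2\Big).$$

(b) Each member of $\mathcal U_{I,C}$ is a sum of components fitting $(I,C)$, with mass a multiple of $\lambda$. Every sum of such components of mass $w\le1$ is within $O(\epsilon w)+\lambda$ in $L^1(\mathbb R)$ of a member that has no more components and no more mass.

*Proof.* Rescale $I$ to $[0,1]$, preserving masses.

(a) Let $s$ be the least power of two that is at least $\max\{\eta,\sum_i w_i\sigma_i^{-2}\}$. Then $s\le2\alpha^{-2}$, $|h'|\le s$ and $0\le h(0)\le1/\alpha$. By Lemma 5, $h-h(0)$ is uniformly within $\rho s$ of some $v\in V$, and $|v|\le2s$. So the Chebyshev coefficients of $v$ on each piece have magnitude at most $4s$.

Round these coefficients to multiples of $\rho s/\ell$, round $h(0)$ to a multiple of $\eta$, and take the positive part of the sum. The error is $O(\eta+\rho s)$. There are $n^{O(1)}(\ell/\rho)^{O(\ell^2)}$ possible outcomes.

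(b) The right endpoint of $C$ splits $I$ into at most two intervals, and a fitting Gaussian is outer for both. By Lemma 5, it lies within $\epsilon+\rho/\alpha^2=2\epsilon$ in $L^1(\mathbb R)$ of a fixed space of dimension $O(\ell^2)$. Apply Carathéodory's theorem to the approximants. This reweights the sum onto $O(\ell^2)$ of its components, preserves its mass, and changes it by at most $4\epsilon w$.

The fitting parameters $(\mu,\sigma)$ form a polygon inside $[0,1]\times[\alpha,1]$. Round them to an $\epsilon\alpha$-net of that polygon. Round the mixing proportions to multiples of $\epsilon^2$ summing to one, and round the total mass down to a multiple of $\lambda$. These steps cost $O(\epsilon w)+\lambda$. There are $n^{O(1)}\epsilon^{-O(\ell^2)}$ possible outcomes. ∎

### 3.4 The dynamic program

A *plan* consists of a tree and a choice of $h_I\in\mathcal H_I$ and $u_I\in\mathcal U_{I,C_I}$ at each node. We require $h_{\rm root}=0$. We also require that the $u_I$ have at most $k$ components and mass at most one in total. The *output* of the plan is $g=\sum_Iu_I$.

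Let $\gamma_{C_I}$ be a nonnegative multiple of $\eta$, computed by a fixed rule, that is within $\eta$ of $\int_{C_I}(h_I+u_I)$. The *cost* of the plan is
$$D(\gamma)+E,\qquad\text{where}\quad E=\sum_{I'\text{ child of }I}\|h_I+u_I-h_{I'}\|_{L^1(I')}.$$

**The cost controls $D(g)$.** Put $g^\circ=\sum_Iu_I1_I$, so that $\|g-g^\circ\|_1\le\epsilon$. On $C_I$, the difference $g^\circ-(h_I+u_I)$ is the telescoping sum of the mismatches $h_J+u_J-h_{J'}$ over the edges from the root to $I$. Hence $\sum_C|g(C)-\gamma_C|\le E+2\epsilon$, and
$$D(g)-2\epsilon\le\text{cost}\le D(g)+2E+2\epsilon.\tag{2}$$

**A cheap plan exists.** Apply Lemma 4 to $g^*\in\mathcal G_k$. Replace the sum assigned to each node by its approximation $u_I$ from Lemma 6(b). At most $k$ nodes receive components, so $D(g)\le D(g^*)+O(\epsilon)$.

Let $h_I^*$ be the sum of $u_J$ over the proper ancestors $J$ of $I$, and let $h_I$ be its approximation from Lemma 6(a). The nodes $t$ levels below $J$ are disjoint and have length at most $(2/3)^t|J|$. So the squared lengths of all proper descendants of $J$ sum to at most $2|J|^2$. Since components of $u_J$ have $\sigma\ge\alpha|J|$,
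$$E\le2\sum_I\|h_I-h_I^*\|_{L^1(I)}=O(|Z|\eta+\rho/\alpha^2)=O(\epsilon).$$
By (2), the output of any plan whose cost is within $O(\epsilon)$ of the minimum satisfies (1).

**Finding such a plan.** Use a table indexed by:

* a block $I$ and a function $h_I\in\mathcal H_I$;
* the number of components and the mass used in the subtree of $I$;
* the scan values $r$ on entering and on leaving $I$.

Masses are multiples of $\lambda$ in $[0,1]$, and scan values are multiples of $\eta$ in $[0,\lambda]$. An entry stores the least total of scan payments and edge mismatches within the subtree.

To compute an entry, enumerate $C_I$, $u_I$ and one table entry for each child. Check that the counts and masses add up, and that the scan values chain through the left child, $C_I$ and the right child. Then add the children's values, their mismatches and the payment at $C_I$. At the root require $h=0$ and entering value $\lambda$.

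After rescaling the domain of integration to unit length, each integrand is piecewise Lipschitz with $n^{O(1)}$ bounds. So the integrals can be computed to accuracy $\eta/2$ in time $n^{O(1)}$, which perturbs every cost by at most $\epsilon$. The total time is $n^{O(1)}2^{O(\ell^3)}$. This proves Theorem 1. ∎

## 4. Proof of Theorem 2

As in [LS17], we fit polynomial surrogates of Gaussians to a density estimate. We first enumerate all the breakpoints, which removes the need for quantifier alternation.

Take $p$ from (F4). It vanishes on its unbounded pieces. Fix $g^*\in\mathcal G_k$ with $\|p-g^*\|_1\le5\,\mathrm{OPT}+2\epsilon$.

The *box* $(a,s)$ consists of the Gaussians with $t=s/\sigma\in[\frac12,1]$ and $y=(\mu-a)/s\in[-1,1]$. On a box, the density is an $O(1)$-Lipschitz function of $(t,y)$ in $L^1$. Truncate the density to $[a-3Rs,a+3Rs]$ and Taylor-expand the exponential. This gives a *surrogate* with $L^1$ error $O(\epsilon)$, which on that interval is a polynomial of degree $O(\ell)$ in $(x,t,y)$.

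Let $j=O(\ell)$ bound all degrees. For a polynomial $r$ of degree at most $j$ on an interval $J$, the inequalities of Nikolskii and Markov give
$$\|r\|_\infty=O(j^2)\,\|r\|_1/|J|,\qquad\|r'\|_\infty=O(j^4)\,\|r\|_1/|J|^2.\tag{3}$$
Put $\kappa=c/(kRj^2)$ for a small constant $c$.

**Enumerating boxes.** Start with $Z$ equal to the set of breakpoints of $p$. Call the intervals between consecutive points of $Z$ *cells*. Repeat the following step while possible.

Choose an unused component of $g^*$ whose core meets a cell $J$ with $\kappa|J|\le\sigma\le(k/\epsilon)|J|$. It lies in a box with $s=2^i|J|$ for some $i\in\mathbb Z$ and $a\in\inf J+s\mathbb Z$. Mark it as used, and add $a\pm3Rs$ to $Z$.

Each step has $O(k)$ choices of cell, $O(\log(k/(\epsilon\kappa)))$ choices of scale, and $O(R+1/\kappa)$ choices of position. So we can enumerate all $(k\ell)^{O(k)}$ possible sequences of boxes without knowing $g^*$.

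Consider the true sequence. Let $r$ be $p$ minus the weighted surrogates of the used components, and let $g_2$ be the sum of the unused components. The function $r$ is a polynomial on each final cell and vanishes outside the cells.

Let $E$ consist of the complement of the cells, together with every intersection of an unused core with a cell $J$ for which $\sigma<\kappa|J|$. Then $|E\cap J|\le2kR\kappa|J|$ for every cell, so (3) gives $\int_E|r|\le0.01\|r\|_1$.

A Gaussian puts mass at most $\epsilon/k$ on any cell with $\sigma>(k/\epsilon)|J|$. Since the procedure has stopped, it follows that $g_2(E^c)=O(\epsilon)$. Therefore
$$0.99\|r\|_1\le\int_{E^c}|r|\le\|r-g_2\|_1+O(\epsilon)\le5\,\mathrm{OPT}+O(\epsilon).$$

**Optimizing within the boxes.** For each sequence, let $\theta$ collect the weights in $[0,1]$ and the box parameters. There are at most $3k$ variables. By (3), a Riemann sum with $O(j^4)$ points per cell approximates the $L^1$ norm of the residual within a factor $1\pm0.01$, for all $\theta$ simultaneously. This sum has the form $\sum_\nu|P_\nu(\theta)|$, with $(k\ell)^{O(1)}$ polynomials of degree $O(\ell)$.

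List their sign vectors using (F5). On each sign vector the objective is a polynomial. So in time $(k\ell)^{O(k)}$ we can decide whether the objective is below a given threshold somewhere in a given product of intervals. Bisect first on the threshold and then on the coordinates. After $O(k\log(k/\epsilon))$ decisions, we have a point within $\epsilon/k$ in each coordinate of an $\epsilon$-optimal point.

The best sequence gives a $k$-sum $g$ with
$$\|p-g\|_1\le\frac{5\cdot1.01}{0.99^2}\,\mathrm{OPT}+O(\epsilon).$$
Hence $\|f-g\|_1\le9.2\,\mathrm{OPT}+O(\epsilon)$. Normalizing $g$, or outputting any Gaussian if $g=0$, at most doubles this error. ∎

## 5. Proof of Theorem 3

Let $\Phi$ be a 3-CNF formula on $n$ variables, with $n$ sufficiently large. Set
$$d=\Big\lceil\sqrt{n/\lfloor\log_2n\rfloor}\Big\rceil,\quad D=16d,\quad W=8n^3,\quad X=n^{10},\quad N=n^{65d},\quad M=N^{23}.$$
Then $\log M=\Theta(\sqrt{n\log n})$. The reduction takes time $M^{O(1)}$ and has four steps:

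1. Encode an assignment in an integer polynomial whose values have only $O(\log M)$ bits.
2. Represent the polynomial by $d$ Gaussians.
3. Express the constraints on its values as an interpolation problem.
4. Hide everything except the interpolation points under a fine layer of Gaussians.

### 5.1 From formulas to polynomials

Split the variables into groups of at most $\lfloor\log_2n\rfloor$, indexed by pairs $(a,i)$ with $0\le a<d$ and $1\le i\le d$. Choose $3d$ distinct primes $p_{c,i}\in(n,2n]$, where $c\in\{1,2,3\}$.

A *table* has an entry in $\{0,\dots,p_{c,i}-1\}$ for each $(c,a,i)$. The low bits of this entry are read as copy $c$ of the assignment to group $(a,i)$. We impose two kinds of *tests*:

* for each variable, its three copies agree;
* each clause is satisfied when its $c$-th literal is read from copy $c$.

Some table passes all tests exactly when $\Phi$ is satisfiable.

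A test is *visible* at an integer $u$ if $u\equiv a\pmod{p_{c,i}}$ for every entry $(c,a,i)$ it reads. A test reads at most three entries, and these have distinct primes. By the Chinese remainder theorem, it is visible somewhere among any $W$ consecutive integers.

For each integer $u\in[X,2X]$, let $S_u$ be the set of integers $v\in[0,n^{14d}]$ such that every test visible at $u$ passes when each entry $(c,a,i)$ it reads is set to $v\bmod p_{c,i}$.

**Lemma 7.** (a) If $\Phi$ is satisfiable, there is a polynomial $P$ of degree less than $d$, with integer coefficients in $[0,(2n)^{3d}]$, such that $P(u)\in S_u$ for all $u$.

(b) If a real polynomial $P$ of degree at most $D$ has $\operatorname{dist}(P(u),S_u)\le W^{-D}/4$ at $W$ consecutive integers, then $\Phi$ is satisfiable.

*Proof.* (a) Modulo each prime, interpolate a passing table at $a=0,\dots,d-1$. Combine the coefficients by the Chinese remainder theorem. Then $P(u)\equiv P(a)$ whenever $u\equiv a$ modulo one of the primes. Also $0\le P(u)\le d(2n)^{3d}(2X)^d\le n^{14d}$.

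(b) Let $v_u\in S_u$ be nearest to $P(u)$, and let $P_0$ interpolate $v_u$ at the first $D+1$ of the integers. At each of the $W$ integers, the absolute values of the Lagrange basis polynomials sum to at most $W^D2^D/D!\le2W^D$. Hence $|P_0(u)-v_u|<1$ there.

By Newton's formula, $P_0$ is integer-valued and $D!\,P_0$ has integer coefficients. So $P_0(u)=v_u$ at all $W$ integers. Since our primes exceed $D$, the residue $P_0(u)\bmod p_{c,i}$ depends only on $u\bmod p_{c,i}$. Every test is visible at one of the $W$ integers, so the table with entries $P_0(a)\bmod p_{c,i}$ passes all tests. ∎

### 5.2 From polynomials to Gaussians

Put
$$x_u=\ln(u/X),\qquad\psi(x)=n^{-15d}e^{-dx^2},\qquad T_u=\psi(x_u)S_u\subseteq[0,n^{-d}].$$

**Lemma 8.** (a) If $\Phi$ is satisfiable, some $d$-sum $b$ has $b(x_u)\in T_u$ for all $u$. Its components have height at most one, means in $[0,\frac12]$, and width $(2d)^{-1/2}$.

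(b) If $\Phi$ is unsatisfiable and a $d$-sum $b$ has $b(x_u)\le1$ for all $u$, then for some $u$,
$$\operatorname{dist}(b(x_u),T_u)\ge2/N\quad\text{and}\quad|b-b(x_u)|\le N^{-3}\ \text{ on }[x_u,x_u+N^{-4}].$$

*Proof.* (a) Take $b(x)=\psi(x)P(Xe^x)$ with $P$ from Lemma 7(a), and use $e^{jx-dx^2}=e^{j^2/(4d)}e^{-d(x-j/(2d))^2}$.

(b) The points $a_j=\ln(1+j/n)$, for $0\le j\le n$, are among the $x_u$ and are at least $1/(2n)$ apart. Since $2d<n-1$, some interval $(a_{j-1},a_{j+1})$ contains no mean of $b$. Put $u_0=X(1+j/n)$ and $K=[a_j,a_j+W/X]$. For $u_0\le u<u_0+W$, the interval $[x_u,x_u+N^{-4}]$ lies in $K$.

Let $b_1$ be the sum of the components that reach $N^{-5}$ somewhere on $K$. Then $|b-b_1|\le dN^{-5}$ on $K$. Take such a component $G$, and $y\in K$ with $G(y)\ge N^{-5}$. One point $a\in\{a_{j-1},a_{j+1}\}$ lies between $y$ and the mean $\mu$. It satisfies $|y-a|\ge1/(3n)$ and $G(y)\le G(a)\le1$. Therefore
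$$5\ln N\ge\ln\frac{G(a)}{G(y)}\ge\frac{|y-a|\,|y-\mu|}{2\sigma^2}.$$
This gives $|y-\mu|/\sigma^2\le30n\ln N\le n^2$, and hence $\sigma^{-2}\le3n^3$.

It follows that $|G|\le3$ on the complex disc of radius $n^{-2}$ about $y$, and so on the disc of radius $n^{-2}/2$ about $a_j$. By Cauchy's estimate, $|G'|=O(n^2)$ on $K$. This proves the second conclusion for all $W$ values of $u$.

The function $\Psi(u)=(b_1/\psi)(\ln(u/X))$ is analytic on $|u-u_0|\le X/(4n^2)$ and is bounded there by $3de^dn^{15d}$. Also $4n^2W/X\le1/(nW)$. So on $|u-u_0|\le W$, its Taylor polynomial of degree $D$ has error at most
$$3de^dn^{15d}(nW)^{-D}=o(W^{-D}).$$
Suppose that $\operatorname{dist}(b(x_u),T_u)<2/N$ for all $W$ values of $u$. Since $W^D\le n^{49d}$, we get
$$\operatorname{dist}(\Psi(u),S_u)\le3e^dn^{15d}/N=o(W^{-D}).$$
Lemma 7(b), applied to the Taylor polynomial, shows that $\Phi$ is satisfiable, a contradiction. ∎

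### 5.3 From value constraints to interpolation

We need a gadget that forbids one value of a locally constant background. Let
$$H(z)=2^{-(5z^2-3z)/2}.$$
Its values at $-1,0,1$ are $\frac1{16},1,\frac12$. For $\mathbf t=(t_{-1},t_0,t_1)$ near zero, let $H_{\mathbf t}$ be the exponential of a quadratic that takes the values $H(j)-t_j$ at $j=-1,0,1$. It is a multiple of a Gaussian, and its parameters depend smoothly on $\mathbf t$.

**Lemma 9.** For some $z_*\in(\frac65,\frac32)$, the function $F(t)=t+H_{(t,t,t)}(z_*)$ satisfies $F(0)-F(t)=\Theta(t^2)$ near $t=0$.

*Proof.* The quadratics interpolating $1/H$ and $1/H^2$ at $-1,0,1$ are
$$q=8z^2-7z+1,\qquad q_2=129z^2-126z+1.$$
By Lagrange interpolation, the first two $t$-derivatives of $\ln H_{(t,t,t)}(z)$ at zero are $-q(z)$ and $-q_2(z)$. Hence
$$F'(0)=1-H(z_*)q(z_*),\qquad F''(0)=H(z_*)(q^2-q_2)(z_*)=16H(z_*)\,z_*(z_*^2-1)(4z_*-7).$$
The product $Hq$ equals $4.12/2^{1.8}>1$ at $6/5$ and $8.5/2^{27/8}<1$ at $3/2$. Choose $z_*$ between these points with $H(z_*)q(z_*)=1$. Then $F'(0)=0$ and $F''(0)<0$. ∎

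The function $1/H-q$ has a positive fourth derivative, so its four zeros $-1,0,1,z_*$ are simple. Thus $z_*$ is efficiently computable.

A *pin* is a pair $(\xi,y)$ asking for the value $y$ at the point $\xi$. Put $\tau=N^{-15}$ and $\tau'=N^{-23}$. A *wall* at $c$ of level $v$ is the triple of pins $(c,v)$ and $(c\pm\tau',v-N^{-3})$. For each $u$, do the following.

* Place a wall at $x_u$ of level $1/n$.
* Choose a set $\mathcal F_u$ of multiples of $N^{-2}$ in $[0,2/n]$. It must contain all those at distance at least $1.5/N$ from $T_u$, and none at distance less than $1/N$. The slack permits finite-precision computation.
* For the $i$-th element $s$ of $\mathcal F_u$, put $c=x_u+iN^{-7}$. Place the *probe* $\{(c+j\tau,\,s+H(j)):j=-1,0,1\}$. Place its *companion wall* at $c+z_*\tau$, with level $s+F(0)-N^{-5/2}$.

Let $m$ be $d$ plus the number of walls and probes. Then $m\le N^3$. There are at most $M$ pins. Their positions lie in $[-1,1]$ and are at least $1/M$ apart, and their values lie in $[0,2]$.

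**Lemma 10.** (a) If $\Phi$ is satisfiable, some $m$-sum matches all pins within $M^{-100}$. Its components have height at most $3$, means in $[-1,1]$, and widths in $[1/M,1]$.

(b) If $\Phi$ is unsatisfiable, every $m$-sum misses some pin by more than $N^{-4}$.

*Proof.* (a) Start with $b$ from Lemma 8(a), and write $t=b(x_u)$. At all pins belonging to $u$ we have $b=t+O(N^{-3})$.

For each probe, add the component $G$ for which $b+G$ matches its three pins exactly. Then $G(c+z\tau)=H_{\mathbf t}(z)$ with $t_j=t-s+O(N^{-3})$. So $G$ has height at most $3$, width $\Theta(\tau)$, and mean $c+O(\tau)$. At the companion wall,
$$b+G=s+F(t-s)+O(N^{-3}).$$
Since $1/N\le|t-s|\le2/n$, Lemma 9 shows that this is $\Omega(N^{-2})$ below the wall's level. Across the wall, $b+G$ varies by $O(N^{-8})$. Both statements also hold for $b$ alone at the wall at $x_u$.

At every wall, the residual values $r_{-1},r_0,r_1$ therefore lie between $\Omega(N^{-2})$ and $2$, and $r_0-r_{\pm1}=(1+o(1))N^{-3}$. Interpolate them with one more component. Its mean is within $\tau'/2$ of the center, and
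$$(\tau'/\sigma)^2=\ln\frac{r_0^2}{r_{-1}r_1}$$
lies between $\Omega(N^{-3})$ and $O(1/N)$. Hence $\tau'\le\sigma\le N^2\tau'$, and the height is at most $3$.

Each added component is at most $e^{-N}$ at every pin where we did not account for it. The total error at a pin is at most $me^{-N}\le M^{-100}$.

(b) Suppose an $m$-sum $g$ matches all pins within $N^{-4}$. Consider a wall or probe with center $c$ and spacing $h$. We have $g(c)-\frac12(g(c-h)+g(c+h))\ge\frac12N^{-3}$. So we can choose a component $G$, the *owner* of the triple, with
$$G(c)-\tfrac12\big(G(c-h)+G(c+h)\big)\ge\tfrac12N^{-6}.$$
Here $G(c)\le2$ and $G(c\pm h)\le2G(c)$. By the AM–GM inequality,
$$\frac{h^2}{2\sigma^2}=\ln\frac{G(c)}{\sqrt{G(c-h)G(c+h)}}\ge\tfrac14N^{-6}.$$
Since $\ln G$ is quadratic, for $y\ge N^7$ we obtain
$$G(c\pm yh)\le2\cdot2^y\exp\!\big(-\tfrac14N^{-6}y(y-1)\big)\le e^{-N}.$$

Thus a wall's owner is at most $e^{-N}$ at all pins outside that wall. A probe's owner is at most $e^{-N}$ at all pins outside the probe and its companion. Each owner is at least $\frac12N^{-6}$ at its own center, so the owners are distinct. The other components form a $d$-sum $b$.

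The walls at the points $x_u$ give $b(x_u)\le1/n+N^{-4}$. Take $u$ from Lemma 8(b) and put $t=b(x_u)$. The multiple $s$ of $N^{-2}$ nearest to $t$ belongs to $\mathcal F_u$. The owner $G$ of its probe satisfies
$$G(c+j\tau)=H(j)-(t-s)+O(N^{-3}),\qquad j=-1,0,1.$$
At the center of the companion wall, Lemma 9 now gives
$$g\ge b+G\ge s+F(t-s)-O(N^{-3})\ge s+F(0)-O(N^{-3}).$$
This exceeds the wall's level by more than $N^{-4}$, a contradiction. ∎

### 5.4 From interpolation to density fitting

We cover everything except small windows at the pins with a *carpet* of narrow Gaussians. By adjusting its weights, the carpet can absorb any small smooth function. Its ripples force every good approximation to spend one component per carpet Gaussian.

Write the pins as $(\xi_i,y_i)$, and set
$$w=M^{-6},\quad\Delta=M^{-11},\quad a=M^{-12},\quad h=M^{-38},\quad\omega=M^{-50}.$$
Define $S=\Theta(\sqrt{\log M})$ by $e^{-2\pi^2S^2}=a$. Below, *negligible* means $O(M^{-100})$.

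The *windows* are $J_i=[\xi_i,\xi_i+w]$. Let $\Omega$ be the set of points of $[-M,M]$ at distance at least $2\Delta$ from all windows, and let $\Lambda=\Omega\cap h\mathbb Z$. The *depth* of a point is its distance from $\Omega^c$. Let $s(z)$ equal $1/10$ at depth at most $\Delta$ and $S$ at depth at least $2\Delta$, and let it be linear in the depth in between. Define
$$C_z=h\,\varphi_{z,hs(z)},\qquad C=\sum_{z\in\Lambda}C_z,\qquad f_0=C+\omega\sum_iy_i1_{J_i},\qquad k=|\Lambda|+m.$$
Then $\int f_0=2M+o(1)$. Since $C_z(x)\le4e^{-(x-z)^2/(2h^2S^2)}$, we have $C=O(S)$ everywhere. For the same reason, the terms with $|z-x|>Mh/2$ contribute negligibly to $C(x)$.

We use the Poisson summation formula
$$\theta_s(y):=\sum_{j\in\mathbb Z}\varphi_{0,s}(y-j)=1+2\sum_{l\ge1}q^{l^2}\cos(2\pi ly),\qquad q=e^{-2\pi^2s^2}.\tag{4}$$
The *peak* of $z\in\Lambda$ is $[z-h/4,z+h/4]$. Its *valleys* are the two adjacent intervals of length $h/2$.

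**Lemma 11.** The average of $C$ on each peak exceeds its average on either adjacent valley by at least $a/2$.

*Proof.* Suppose $z$ has depth at least $\Delta/2$. All lattice points within $Mh$ of $z$ belong to $\Lambda$, and their values of $s$ differ from $s(z)$ by at most $M^{13}h$. For $s\ge1/10$ we have $|\partial_s\varphi_{0,s}|=O(1)$. So for $|x-z|\le h$,
$$C(x)=\theta_{s(z)}(x/h)+O(M^{14}h),$$
and the error is $o(a)$. By (4), the difference of averages for $\theta_{s(z)}$ is
$$\frac8\pi\Big(q-\frac{q^9}3+\frac{q^{25}}5-\cdots\Big)\ge q\ge a.$$

If $z$ has depth less than $\Delta/2$, all points of $\Lambda$ within $Mh$ of $z$ have $s=1/10$. The term $C_z$ alone puts mass more than $0.98h$ on the peak. Up to a negligible error, $C(x)\le\theta_{1/10}(x/h)$ nearby, and this function has mass less than $0.02h$ on a valley. ∎

**Lemma 12.** (a) If $\Phi$ is satisfiable, some $k$-sum $g$ has $\|g-f_0\|_1=O(SM^{-59})$.

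(b) If $\Phi$ is unsatisfiable, every $k$-sum $g$ has $\|g-f_0\|_1>\frac12M^{-57}$.

*Proof.* (a) Let $b$ be the $m$-sum from Lemma 10(a). Then $b\le M$, $|b'|\le M^2$, and $b$ has negligible mass outside $[-M,M]$. Take the $k$-sum
$$g=\omega b+\sum_{z\in\Lambda}(1-\omega b(z))\,C_z .$$
Then
$$(g-f_0)/\omega=b-\sum_zb(z)C_z-\sum_iy_i1_{J_i}.$$
We bound the $L^1$ norm of this function on three regions.

* At depth at least $3\Delta$, (4) gives $\sum_zb(z)C_z(x)=b(x)\theta_S(x/h)+O(SM^3h)=b(x)+O(Ma)$. This region contributes $O(M^{-10})$.
* The points within $3\Delta$ of $\partial\Omega$ have measure $O(M\Delta)$, and the function is $O(MS)$ there. They contribute $O(SM^{-9})$.
* All other points lie in windows or outside $[-M,M]$, and the carpet's contribution there is negligible. On $J_i$ we have $|b-y_i|=O(M^2w)$. These points contribute $O(M^3w^2)=O(M^{-9})$.

Multiplying by $\omega$ proves (a).

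(b) Suppose $\|g-f_0\|_1\le\frac12M^{-57}$. Then $g$ has mass at most $3M$. Write $g=g_0+b$, where $g_0$ collects the components with $\sigma\le M^{-12}$ and mean within $\Delta$ of $\Omega$.

We have $|\varphi'_{\mu,\sigma}(x)|\le\min\{\sigma^{-2},|x-\mu|^{-2}\}$. Hence $|b'|\le3M^{25}$ within distance $h$ of $\Omega$. So the averages of $b$ on a peak and an adjacent valley differ by $O(M^{-13})=o(a)$. On these intervals $f_0=C$, and the average of $|g-f_0|$ is at most $M^{-19}$.

By Lemma 11, $g_0$ has a strictly larger average on each peak than on either adjacent valley. Fix a minimizer of $g_0$ in every valley. For each $z\in\Lambda$, there is a local maximum strictly between the two minimizers adjacent to $z$. These maxima are distinct. By (F2), $g_0$ has at least $|\Lambda|$ components, so $b$ is an $m$-sum.

Every component of $g_0$ and of $C$ is centered at least $M$ widths away from all windows, so their mass on the windows is negligible. Therefore
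$$\int_0^w\sum_i\big|b(\xi_i+t)/\omega-y_i\big|\,dt<M^{-7}=w/M.$$
For some $t$, the $m$-sum $b(\cdot+t)/\omega$ matches all pins within $1/M$. This contradicts Lemma 10(b). ∎

### 5.5 Conclusion

The density $f_0/\int f_0$ has variation $M^{O(1)}$ and negligible mass outside $[-2M,2M]$. In time $M^{O(1)}$ we can therefore compute a histogram density $f$, with dyadic bins and masses, at negligible $L^1$ distance from it. We can sample from $f$ exactly, generating digits on demand.

Put $\epsilon=M^{-59}$. After normalization, Lemma 12 gives:

* if $\Phi$ is satisfiable, then $\mathrm{OPT}=O(SM^{-60})\le\epsilon$;
* if $\Phi$ is unsatisfiable, then $\mathrm{OPT}\ge M\epsilon/6$.

Since $k\le3M^{39}$, we have $(k/\epsilon)^{1/100}=o(M)$. So an algorithm for task 2 decides $\Phi$.

Given an algorithm for task 1, run it on samples from $f$, stopping it at its time bound $T$. Reject unless it outputs some $g\in\mathcal G_k$. Then estimate
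$$\|f-g\|_1=2\,\mathbb E_{x\sim f}\max\{0,\,1-g(x)/f(x)\}$$
to within $\epsilon$, with probability $0.99$, in time $(MT)^{O(1)}$. Accept if the estimate is below $M\epsilon/12$. This decides $\Phi$ with bounded error.

Finally, $L=\log(k/\epsilon)=\Theta(\sqrt{n\log n})$, so $L^2/\log L=\Theta(n)$. If $T=O(2^{cL^2/\log L})$, either procedure decides 3-SAT in time $2^{O(cn)+o(n)}$. For small enough $c$, this contradicts the randomized ETH. ∎

## References

* [ADLS17] J. Acharya, I. Diakonikolas, J. Li, L. Schmidt. Sample-optimal density estimation in nearly-linear time. SODA 2017.
* [AJOS14] J. Acharya, A. Jafarpour, A. Orlitsky, A. T. Suresh. Near-optimal-sample estimators for spherical Gaussian mixtures. NIPS 2014.
* [Aro98] S. Arora. Polynomial time approximation schemes for Euclidean traveling salesman and other geometric problems. J. ACM, 1998.
* [CL26] S. Compton, J. Li. Density estimation for Hellinger via minimum-distance estimators: mixtures of Gaussians, log-concave, and more. arXiv:2606.11469.
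* [CW03] M. Á. Carreira-Perpiñán, C. K. I. Williams. On the number of modes of a Gaussian mixture. Scale-Space 2003.
* [DK14] C. Daskalakis, G. Kamath. Faster and sample near-optimal algorithms for proper learning mixtures of Gaussians. COLT 2014.
* [DL01] L. Devroye, G. Lugosi. *Combinatorial Methods in Density Estimation.* Springer, 2001.
* [GR87] L. Greengard, V. Rokhlin. A fast algorithm for particle simulations. J. Comput. Phys., 1987.
* [HC26] H. He, G. Cheng. Sharp proper estimation of fixed-component Gaussian location mixtures in polynomial time. arXiv:2608.12701.
* [IP01] R. Impagliazzo, R. Paturi. On the complexity of $k$-SAT. J. Comput. Syst. Sci., 2001.
* [KMV10] A. T. Kalai, A. Moitra, G. Valiant. Efficiently learning mixtures of two Gaussians. STOC 2010.
* [LLM22] A. Liu, J. Li, A. Moitra. Robust model selection and nearly-proper learning for GMMs. NeurIPS 2022; arXiv:2106.02774.
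* [LS17] J. Li, L. Schmidt. Robust and proper learning for mixtures of Gaussians via systems of polynomial inequalities. COLT 2017. Constants are quoted from the earlier version, arXiv:1506.01367.
* [Ren92] J. Renegar. On the computational complexity and geometry of the first-order theory of the reals, Part I. J. Symbolic Comput., 1992.
* [WY20] Y. Wu, P. Yang. Optimal estimation of Gaussian mixtures via denoised method of moments. Ann. Statist., 2020.
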